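\documentclass[12pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}
\newcommand{\ms}{\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\Sz}{\mathbf S}
\newcommand{\Ma}{\mathbf M}
\newcommand{\dd}{\mathfrak d}
\newcommand{\e}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\set}{set}
\DeclareMathOperator{\tr}{tr}

\begin{document}

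\title{A nonexistence theorem for size-minimizing currents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We construct a $C^\infty$ Riemannian metric on $\R^n$ and a compact, smooth, embedded boundary $\Gamma$ for which no integral current minimizes the size. The dimension and the codimension are large. The main point is that a minimal set can contain closed cycles at arbitrarily small scales, and that size minimization can force their multiplicities to grow faster than their areas decay.

\ms\noindent{\bf R\'esum\'e en Fran\c cais.}
On construit une m\'etrique riemannienne $C^\infty$ sur $\R^n$ et un bord compact, lisse et plong\'e, pour lesquels aucun courant entier ne minimise la taille. La dimension et la codimension sont grandes.

\ms\noindent{\bf Key words/Mots cl\'es.}
Plateau problem, Size-minimizing currents, Nonexistence, Minimal sets.

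\tableofcontents

\section{Introduction}\label{S1}

Let $\Gamma\subset\R^n$ be a compact oriented smooth submanifold of dimension $d-1$, without boundary. An integral current $T$ of dimension $d$ is given by an oriented rectifiable set and an integer multiplicity $\theta$. We call $\set(T)$ the set where $\theta\neq0$. Given a positive weight $f$, the size and the mass of $T$ are
\begin{equation}
\Sz_f(T)=\int_{\set(T)}f\,d\cH^d,\qquad \Ma_f(T)=\int_{\set(T)}f\,|\theta|\,d\cH^d,
\end{equation}
and we omit $f$ when $f\equiv1$. We consider the following Plateau problem:
\begin{equation}\label{1a2}
\text{minimize the size among compactly supported integral currents $T$ with $\partial T=\Gamma$.}
\end{equation}
This is the version with currents that describes soap films, because it allows triple junctions. For the mass, minimizers exist by the theorem of Federer and Fleming, in all dimensions and for instance in any Riemannian metric that is Euclidean near infinity. For the size, the multiplicities of a minimizing sequence are not controlled, and existence is an old question; see \cite{Mo}, \cite{DH} and \cite[Section 2.5]{Dpc}. Our main result says that there is no such general theorem for the size.

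\begin{thm}\label{t1}
If $d$ and $n-d$ are large enough, there are a $C^\infty$ Riemannian metric on $\R^n$, Euclidean outside a compact set, and a compact oriented embedded $C^\infty$ submanifold $\Gamma$ of dimension $d-1$, without boundary, such that \eqref{1a2} has no solution when $\cH^d$ is computed in this metric.
\end{thm}

We will deduce this from an example where the metric is conformal to a flat one. Set $\T^2=\R^2/2\pi\Z^2$.

\begin{thm}\label{t2}
For some $d<n$, there are a null-homologous submanifold $\Gamma$ as above in the flat manifold $\T^2\times\R^{n-2}$, and a $C^\infty$ weight $f>0$ equal to $1$ outside a compact set, such that $\Sz_f$ has no minimizer in \eqref{1a2}. Given $j$, we can take $\|f-1\|_{C^j}$ as small as we want, with the same $d$ and $n$.
\end{thm}

By the compactness theorem, the mass tends to $+\infty$ along every minimizing sequence that stays in a compact set. Let us also say what we do not prove. We need the metric or the weight, so the case of the Euclidean metric on $\R^n$ is not decided here. The dimensions come from compactness arguments, and we have no explicit value for them.

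\ms
Let us compare with earlier work. Morgan \cite{Mo} solved \eqref{1a2} in codimension one when $\Gamma$ lies on the boundary of a convex body. De Pauw and Hardt \cite{DH} studied functionals between size and mass. If one gives up the multiplicities and looks for a closed set that spans $\Gamma$ in \v Cech homology, minimizers exist; see \cite{DP} for $d=2$ and \cite{Fa,La} in general. The difficulty is to return from the minimal set to the original class of competitors. For the closely related sliding problem, David and Labourie \cite{DL} do this when $d=2$, under an access condition on $\Gamma$, by constructing Lipschitz retractions onto the minimal set. Their proof only uses almost minimality, and so it allows H\"older weights. Theorem \ref{t2} shows that in large dimensions, no argument with this flexibility can produce size minimizers.

Smooth metrics with wild singular sets were constructed by Simon \cite{Si2} for stable hypersurfaces and by Liu \cite{Li} for mass minimizers. As in \cite{Si2}, we solve the problem in a thin region around the spine of a cylindrical cone, and correct the error with the metric. But a wild singular set does not prevent existence. We also need an arithmetic mechanism, in the spirit of L.~C.~Young's observation \cite{Yo} that in high codimension the cost of filling a cycle depends on divisibility.

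\ms
The proof has three ingredients. The first is a $2$-complex $K$ with $H_2(K)=\Z^2$, and a chain on $K$ in which no face can be cancelled by adding an integral cycle. We hold $K$ in place with a fine frame of wires. The minimal set then contains a copy of $K$, and a cycle $a\in\Z^2$ can be added to the current for free. We call $a$ the label.

Next we let the shape of $K$ vary slowly with a parameter $s\in\T^2$, while its diameter tends to $0$ as $s\to0$. The label becomes a piecewise constant function of $s$. By choosing the shapes we decide which jumps are cheap, and where. We arrange that the only way to avoid expensive jumps is to have labels that grow like $2^j$ in a sequence of regions tending to $s=0$, and then the mass is infinite.

The wires are not at all a smooth boundary, and the third ingredient removes them. We replace them with a single sheet, which a weight makes so stiff that its edge acts as a prescribed boundary. This weight is the volume of the fibers of an explicit submanifold of a large Euclidean space, so it disappears when we go up in dimension. This is checked with an area-decreasing retraction of the type introduced by Lawlor \cite{Lw}; the fact that large products leave room for such retractions was also used by Zhang \cite{Zh}. Finally, the position of the sheet is controlled from a distance, by a smooth weight $f$.

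Here is the plan. Section \ref{S2} lists the results that we quote, and Section \ref{S3} reduces the theorems to a weighted problem of dimension $4$. The complex and its frames are built in Sections \ref{S4} and \ref{S5}, and Section \ref{S6} describes the films that they bound. In Sections \ref{S7} and \ref{S8} we construct the stiff sheet and the weight $f$. Section \ref{S9} shows that the sheet acts as a frame, and Section \ref{S10} that the multiplicities blow up.

\section{Conventions and standard tools}\label{S2}

We refer to \cite{Fe} for currents, flat chains modulo an integer, and their compactness theorems. Slices are always taken at generic values, and $I$ is the identity. If $\Psi$ is Lipschitz, the current swept out by $R$ during the linear homotopy from $I$ to $\Psi$ has size at most $C\int_{\set(R)}|\Psi-I|$. The size is lower semicontinuous under local bounds on the mass and boundary mass, and the deformation theorem holds with simultaneous estimates on size and mass \cite{Al,DH,Wh1}.

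When we speak of the mean curvature of a current, we mean that of $\set(T)$ with multiplicity one. A bound on it gives the usual lower density bound on the support. We use the following two results.

\ms\noindent{\bf Regularity} (\cite{A1,Si1}; see also \cite[Section 4]{CES}).
Let $Y$ be the union of three half lines that meet at $120^\circ$. If an integral $4$-varifold in a unit ball has small mean curvature, and is close enough in measure to a plane or to $\R^3\times Y$ with multiplicity one, then in the half ball its support is a small $C^1$ perturbation of this cone, face by face. If it is stationary, the $C^1$ norm of the perturbation is at most $C$ times the $L^2$ norm of the distance to the cone. By the reflection principle of \cite{A2}, the same holds near a half plane, for a varifold that is stationary away from the edge and does not charge it. Allard's theorem also holds at a smooth free boundary, for rectifiable varifolds with density at least $1$ and mass ratio close to $1/2$ \cite{GJ}.

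\ms\noindent{\bf Limits} (the limiting theorem of \cite{La}, with \cite[Proposition 20.9]{Dss}).
Take as sliding boundary a locally finite union of disjoint parallel planes. Let $E_i$ be closed sets such that $\cH^4\res E_i$ converges weakly. Suppose that for each ball there are $\e_i\to0$ such that
\[
\cH^4(E_i\cap\{\Psi\ne I\})\le(1+\e_i)\,\cH^4(\Psi(E_i\cap\{\Psi\neq I\}))+\e_i
\]
for all Lipschitz sliding deformations $\Psi$ in this ball. Then the limit is $\cH^4\res E$, where $E$ is its support, and $E$ is sliding minimal: $\cH^4(E\cap B)\le\cH^4(\Psi(E)\cap B)$ for each sliding deformation $\Psi$ in a ball $B$.

\begin{lem}\label{l2a}
Let $S,S_0$ be integral $4$-currents with the same boundary in a ball $B_{2r}\subset\R^{25}$. Suppose that $\Sz(S\res A)\le2\Sz(R)+\eta$ whenever $A$ is a smaller concentric ball and $R$ is an integral current in $B_{2r}$ with $\partial R=\partial(S\res A)$. Then $\Sz(S\res B_r)\le C(r^4+\Sz(S_0\res B_{2r})+\eta)$.
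\end{lem}

\begin{proof}
Set $m(t)=\Sz(S\res B_t)$ and let $r\le t<t'\le3r/2$. Slice $S-S_0$ at a good radius in $(t,t')$, deform the slice onto a grid of mesh $c(t'-t)$, and fill it in the $4$-skeleton. For $c$ small this gives
\[
m(t)\le\tfrac12m(t')+C\,\Sz(S_0\res B_{2r})+\eta+Cr^{25}(t'-t)^{-21}.
\]
Now iterate, with geometrically decreasing steps $t'-t$ whose ratio is close to $1$.
\end{proof}

Our constants will be chosen in the order
\begin{equation}\label{2a1}
\kappa;\quad\alpha,\ H;\quad\mu;\quad\e;\quad\eta;\quad\eta_1;\quad\delta;\quad k;\quad L_0;\quad\rho_0 .
\end{equation}
The constants $H$ and $k$ are large and the others are small, each depending on the previous ones. We write $C_\kappa$ for a constant that may depend on $\kappa$, $\alpha$ and $H$.

\section{Reduction to a weighted problem of dimension 4}\label{S3}

Let $X=\T^2\times\R^2\times\R^{21}$, with coordinates $(s,z,x)$. We set $r=|z|$, $t=x_1$, and
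\begin{equation}\label{3a1}
a=k/\delta^4,\qquad Q=r^2+t^2/a,\qquad W=Q^{k/2},\qquad X^*=\{W>0\}.
\end{equation}
Here $\delta^{-4}=N(N+2)/24$ for an even integer $N$, so that $\delta$ can be arbitrarily small, and $k=3p$ for an integer $p$. Given a closed oriented smooth $3$-manifold $\Gamma'\subset X^*$, let $\cC(\Gamma')$ be the class of locally integral $4$-currents in $X^*$ with bounded support, $\Ma_W<\infty$, and boundary $\Gamma'$ in $X^*$.

\begin{pro}\label{p3}
Let $k$ be large, depending on $\delta$. Let $f'$ be a smooth function on $X$, close enough to $1$ in $C^1$, with $f'-1$ supported in $\{c|s|^2\le r\le1/10,\ |x|\le r\}$ for some $c>0$. If $\cC(\Gamma')$ is not empty and contains no minimizer of $\Sz_{f'W}$, then there is a pair $(\Gamma,f)$ as in the first sentence of Theorem \ref{t2}, with $d=k+4$. For fixed $\delta,k,c$, we have $f\to1$ in $C^\infty$ when $f'\to1$ in $C^\infty$.
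\end{pro}

\begin{proof}
In this proof the constants depend on $N$, but not on $p$. Let $\gamma_N$ be the standard map from $\R P^3$ to the unit sphere of the space of spherical harmonics of degree $N$. It multiplies the metric by $c_N=N(N+2)/3$, and $\Delta\gamma_N=-3c_N\gamma_N$. For points $v,v'$ at distance $\phi\le\pi/2$,
\begin{equation}\label{3a2}
|\langle\gamma_N(v),\gamma_N(v')\rangle|=\frac{|\sin(N+1)\phi|}{(N+1)\sin\phi}\le e^{-\phi^2/C}.
\end{equation}
Let $F=(\R P^3)^p$, which is orientable. For $q=(t,z)\ne0$ and $v\in F$, set
\[
y(q,v)=\big(p^{-1/2}t\gamma_2(v_1),\dots,p^{-1/2}t\gamma_2(v_p),\ z\otimes\gamma_N(v_1)\otimes\dots\otimes\gamma_N(v_p)\big).
\]
We carry along the other $22$ coordinates of $X$ unchanged. This embeds $X^*\times F$ as a submanifold $\Sigma$ of some $\T^2\times\R^{n-2}$, with induced metric $g_X+c_NQ\,g_F$. So the volume of the fibers is a constant times $W$. Set $\ell=(r^2+t^2/p)^{1/2}$, which is comparable to $Q^{1/2}$.

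Let $A_\nu$ be the shape operator of $\Sigma$ for a normal vector $\nu$. It vanishes on pairs of vectors tangent to $X$, because $y$ is linear in $q$. Its trace on the tangent space of $F$ is zero, because $\Delta_Fy$ is tangent to $\Sigma$. We also have the Hilbert--Schmidt bound
\begin{equation}\label{3a3}
\|A_\nu\|_{HS}\le C|\nu|/\ell .
\end{equation}
Indeed, split each factor of the tensor product into its components parallel and orthogonal to $\gamma_N(v_j)$. Modulo multiples of the last component of $y$, which is tangent to $\Sigma$, the second derivatives of $y$ in $v$ then fall into mutually orthogonal groups of bounded cardinality, indexed by the one or two factors $v_j$ involved. They have norm at most $C\ell$. The mixed derivatives in $q$ and $v$ are similar, with norm at most $C$. So \eqref{3a3} follows from Bessel's inequality.

Let $y,y'\in\Sigma$ satisfy $|y-y'|\le\ell(y)/C$. We apply \eqref{3a2} to the last component if $r\ge\ell/2$, and to the first $p$ components otherwise, and get $\dist(v,v')\le C|y-y'|/\ell$. Then $|q-q'|\le C|y-y'|$, and Taylor's formula with the same orthogonality gives $\dist(y'-y,T_y\Sigma)\le C|y-y'|^2/\ell$. Set $\sigma=|\nu|/\ell$. If $y+\nu=y'+\nu'$ with $\sigma,\sigma'<2\sigma_0$, then $|y-y'|^2=\langle y'-y,\nu-\nu'\rangle\le C\sigma_0|y-y'|^2$. Hence $(y,\nu)\mapsto y+\nu$ is a diffeomorphism on $\{\sigma<2\sigma_0\}$, for some $\sigma_0$ independent of $p$.

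On the tube $\{\sigma<\sigma_0\}$ we define a map to $X^*\times F$ by
\[
\Lambda(y(q,v)+\nu)=(\vartheta q,v),\qquad\vartheta=E^{6/k},\qquad E=1-\sigma^2/\sigma_0^2 .
\]
Let $J$ be the largest norm of the pullback by $\Lambda$ of the volume form of the fiber, wedged with a unit simple $4$-covector of $X$. The differential of $y+\nu\mapsto(y,|\nu|)$ is $(I-A_\nu)^{-1}\oplus1$. By \eqref{3a3} and the two vanishing properties of $A_\nu$, it contributes a factor at most $e^{C\sigma^2}$. The dilation multiplies $W$ by $\vartheta^k$. Since $|q|\le\sqrt p\,\ell$, we get
\[
J\le e^{C\sigma^2}E^6\big(1+\sqrt p\,\sigma|\vartheta'|\big)^4\big(1+p\,\vartheta'^2\big)^{1/2},\qquad|\vartheta'|\le\frac{12\sigma}{k\sigma_0^2E}.
\]
For $p$ large, $E(1+\sqrt p\,\sigma|\vartheta'|)\le1$ and $E^2(1+p\vartheta'^2)\le1$. So $J\le Ee^{C\sigma^2}\le e^{-\sigma^2}$, if $\sigma_0$ was chosen small.

Set $f(y+\nu)=1+\chi(\sigma)(f'(y)-1)$, where $\chi=1$ on $[0,\sigma_0]$ and $\chi=0$ near $2\sigma_0$, and set $f=1$ elsewhere. The condition on the support of $f'-1$ implies that all its derivatives vanish faster than any power of $r$. So $f$ is smooth, and tends to $1$ with $f'$. If $f'$ is $C^1$-close to $1$, then $f'\circ\Lambda\le e^{\sigma^2}f$, hence $J\,f'\circ\Lambda\le f$.

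Let $\Gamma$ be the image of $\Gamma'\times F$. For $T'\in\cC(\Gamma')$, the image $T$ of $T'\times F$ has finite mass, and $\Sz_f(T)=c\,\Sz_{f'W}(T')$ with $c=c_N^{k/2}\,\mathrm{vol}(F)$. The flat $(d-1)$-chain $\partial T-\Gamma$ is supported in a manifold of dimension $22<d-1$, so it vanishes. Conversely, let $\partial T=\Gamma$. The map $\Lambda$ is proper on bounded parts of the tube, so we can push $T$ forward and slice by $v\in F$. We get currents $T_v\in\cC(\Gamma')$, and the coarea formula shows that the average of $c\,\Sz_{f'W}(T_v)$ is at most $\Sz_f(T)$; the same holds for the masses. So the two infima agree up to the factor $c$, and if $T$ is a minimizer, so is almost every $T_v$.
\end{proof}

Let us now deduce Theorem \ref{t1} from the example that this will give. We can add normal coordinates in the proof above. We can also multiply everything by a flat torus, because the slices of a minimizer in the product would be minimizers. So we get examples in $\T^j\times\R^{n-j}$ whenever $d$ and $n-d$ are large. Embed $\T^j\times B(0,R)$ in $\R^n$, give it the metric $f^{2/d}g_{\rm flat}$, and extend this metric. The size of a minimizer $T$ would be bounded independently of $R$. By the lower density bound, if $R$ is large, $\spt T$ misses some $\T^j\times\partial B(0,R')$ that encloses $\Gamma$ and $\spt(f-1)$. The part of $T$ inside it minimizes $\Sz_f$ in $\T^j\times\overline B(0,R')$, and then in $\T^j\times\R^{n-j}$ by projection on the ball. This is impossible.

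\section{A complex whose faces cannot be cancelled}\label{S4}

We start from a graph with vertices of degree $2$ or $3$, and replace each edge with an annulus $[0,1]\times S^1$, called a face. We call $h$ the first coordinate, and parallels the circles $\{h=\rm const\}$. At a vertex of degree $3$ the three boundary circles are identified. At a vertex of degree $2$, the incoming circle is attached to the outgoing one by a double cover. So the multiplicity of a $2$-cycle doubles there. In both cases the complex is locally $\R\times Y$. (These are the complexes of generalized Baumslag--Solitar groups.)

A branch consists of a loop with $j$ doubling vertices, based at a vertex of degree $3$, and of the third edge at this vertex, called the stem. We may reverse the orientation of one gluing. If a cycle has multiplicity $x$ on the first face of the loop, it has multiplicity $(\pm2^j-1)x$ on the stem. Take three branches with $\pm2^j=16,-4,-2$. Put a doubling vertex on each of the last two stems, and join the three stems at a central vertex. This is our complex $K$. Its $2$-cycles are given by the integer solutions of
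\begin{equation}\label{4a1}
15x_1=10x_2+6x_3 .
\end{equation}
We identify $H_2(K)$ with $\Z^2$. All the parallels are proportional in $H_1(K;\mathbb Q)$, and the first loop shows that they vanish there. So there is an integer $N_0\ge1$ such that $N_0$ times any parallel bounds in $K$. Set $P=80!$.

\begin{lem}\label{l4}
There is a $2$-chain $T_*$ on $K$, bounded by a given parallel of the first stem, such that for every $a\in H_2(K)$, all the multiplicities of $T_*+a$ are nonzero modulo $P$.
\end{lem}

\begin{proof}
Take $x_i=1$ in each branch, but change $15$ into $16$ between the given parallel and the central vertex. By \eqref{4a1}, a cycle has $2\mid x_1$, $3\mid x_2$ and $5\mid x_3$. The multiplicities of $T_*+a$ are $16+15x_1$, which is not a multiple of $3$, and numbers $c(1+x_i)$ with $1\le|c|\le16$, which are not multiples of $2c$, $3c$ or $5c$ respectively.
\end{proof}

Fix an embedding $\iota:K\to\R^5$, smooth on each face, with $|\iota|\ge1$. We require that near each singular circle the three sheets be ruled by segments orthogonal to the circle, that meet at $120^\circ$ and along which $h$ is arclength. At a doubling vertex, two of the segments are exchanged after one turn. The embedding is completed by general position.

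For $a=(a^1,a^2)\in\Z^2$, set
\begin{equation}\label{4a2}
\xi_1(a)=a^2,\qquad\xi_2(a)=a^1,\qquad\xi_3(a)=2a^1-a^2,\qquad\xi_4(a)=2a^2-a^1 .
\end{equation}
Each $\xi_i$ is an integer combination of the multiplicities of the faces. So there is a smooth map $g_i:K\to S^2\subset\R^3$, constant outside a disk in each face, whose degree on $a$ is $\xi_i(a)$. For $\lambda\in[0,1]^4$, which we call a shape, let $K_\lambda$ be the image of
\begin{equation}\label{4a3}
\iota_\lambda=(0,\lambda_1g_1,\dots,\lambda_4g_4,\kappa\iota,0):K\to\R\times(\R^3)^4\times\R^5\times\R^3=\R^{21}.
\end{equation}
Its area is bounded independently of $\kappa$. We write $x^{(i)}$ for the component of $x$ in the $i$-th factor of $(\R^3)^4$. If $\lambda_i=1$ and the other $\lambda_j$ vanish, then $K_\lambda$ is $C\kappa$-close to a unit sphere, and $a$ is cheap to fill exactly when $\xi_i(a)=0$.

We see $K_\lambda$ as a subset of the space $\R^{23}$ of the variables $(z,x)$, and call $U(b)$ its $b$-neighborhood. For $b\le1/C_\kappa$ there is a $C_\kappa$-Lipschitz retraction from $U(b)$ to $K_\lambda$, which is also Lipschitz in $\lambda$.

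\section{Networks and frames}\label{S5}

We first describe the cross-section of our films. Let $Y\subset\R^2$, and let $y\in\R^2$ be two more coordinates. On a leg of $Y$ with direction $e_0$, call $h$ the linear coordinate along $e_0$. In each slab $\{i<h<i+1\}$, $i\ge1$, we modify the leg by a kink. Given a unit vector $e$ of the $y$-plane, set $n=(e_0+\sqrt3e)/2$. The kink arrives parallel to $e_0$ at a point $q$ with $h(q)=i+\frac12-\frac34\mu$, goes straight to $q'=q+3\mu(e_0-n)$, and leaves parallel to $e_0$. We add two fins, from $q$ to $p=q+\mu n$ and from $q'$ to $p'=q'-\mu n$, and call $p,p'$ the tips. All the angles are $120^\circ$. Along each leg the directions follow a periodic pattern $e,e',-e,-e'$, with $e\perp e'$.

We call $\cN$ the resulting tree; we also allow a single leg, infinite in both directions. Since $\cN$ is uniformly biLipschitz equivalent to a metric tree, it is a Lipschitz retract of any Euclidean space that contains it, with an absolute constant.

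Fix an integer $H'\ge100$. The blocks are the central region where $h<H'$ for the three legs, and the slabs beyond it. They are separated by walls $\{h=i\}$. Set $P'=3PN_0$. We say that a closed set $G$ of locally finite length is admissible if it lies within $H'/20$ of $Y$, and supports a $1$-chain modulo $P'$ with the following properties. Its boundary consists of the tips, with the same sign along each leg and with multiplicity $PN_0$, except that one tip outside the central block may have $PN_0\pm1$. Its flux through each wall is nonzero modulo $P$.

\begin{lem}\label{l5a}
If $\mu$ is small, depending on $H'$, an admissible set $G$ is at least as long as $\cN$ in each open block. If equality holds in all the blocks and $G$ has no length on the walls, then $G=\cN$.
\end{lem}

\begin{proof}
This is a calibration argument, as in \cite{LM}. Suppose that $G$ is no longer than $\cN$ in a given block. Consider first a slab, where $\cN$ has length $1+\frac72\mu$. By the flux condition, $G$ contains an arc that joins the two walls. The rest of $G$ has length at most $4\mu$. No tip, and no pair of tips, has total multiplicity $0$ modulo $P'$, so both tips are attached to the arc. We get a tree with four ends. Let $m$ be a unit vector, and assign $-e_0,e_0,m,-m$ to the left end, the right end, $p$ and $p'$. If the two vectors on one side of the middle edge have a sum of norm at most $1$, the length of the tree is at least $1+\langle m,p-p'\rangle$. Here $p-p'=\mu(5n-3e_0)$. If $p$ is paired with the left end, we take $m=n$ and get $1+\frac72\mu$. In the other two cases we take $m=n-e_0$ and get $1+4\mu$. So equality holds, and all the edges are parallel to those of $\cN$.

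In the central block, the length is at most $3H'(1+4\mu)$. No wall can be separated from the other two, and two disjoint arcs between walls would be too long. So $G$ contains a tripod that joins the three walls. Its length is at least $3H'$, because the three functions $h$ add up to $0$. Hence it lies within $CH'\sqrt\mu$ of a translate of $Y$, and the rest of $G$ has length at most $12H'\mu$. As before, all the tips are attached to the tripod, which is therefore close to $Y$. We can now apply the estimate above in each small slab, and the estimate for tripods in the triangle $\{h<1\}$.

Suppose that equality holds everywhere. The trees match on the walls, because the chain has no boundary there. Each vertex $q$ or $q'$ lies on the line of its fin. Two consecutive vertices in different kinks are joined by an edge parallel to $e_0$. The two fin directions and $e_0$ are linearly independent, so these vertices are those of $\cN$. The remaining vertices are then determined by the directions of the edges.
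\end{proof}

We record a quantitative version. Let $G$ be a small Lipschitz perturbation of $\cN$ with the same tips, and let $\phi$ be the angle between its tangent and the corresponding edge of $\cN$. In each block,
\begin{equation}\label{5a1}
\mathrm{length}(G)-\mathrm{length}(\cN)=\int_G(1-\cos\phi).
\end{equation}
By the same linear independence, the square of the distance from $G$ to $\cN$ in a block is at most $C$ times the sum of \eqref{5a1} over this block and its neighbors.

\ms
We now put kinks on $K_\lambda$. Let $1/\e$ be an integer equal to $2$ modulo $4$. On each face, place kinks as above in the variable $h/\e$, in all the unit intervals except the first and the last. Let $M_\lambda$ be the image of the resulting subset of $K\times\R^2$ by
\begin{equation}\label{5a2}
(p,y)\mapsto\iota_\lambda(p)+\e y/|\nabla h(p)|,
\end{equation}
where the gradient is taken on $K_\lambda$ and $y$ lies in the last factor $\R^3$ of \eqref{4a3}. Let $M'_\lambda$ be $M_\lambda$ without the fins; it is homeomorphic to $K$. For $\e$ small,
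\begin{equation}\label{5a3}
\cH^2(M_\lambda)\le\cH^2(K_\lambda)+C_\kappa\mu ,
\end{equation}
and the same holds locally. Each ball of radius $r\le1/C_\kappa$ centered on $K_\lambda$ has a chart, which is a similarity up to a biLipschitz factor $1+C_\kappa r$, and in which $M_\lambda$ is a piece of $\R\times\e\cN$. To get it, straighten $K_\lambda$ with $h$ as one of the coordinates, and multiply $y$ by $|\nabla h|$.

The tips describe closed curves, which we call the wires. Orient the wires of each face in the same way, give them multiplicity $PN_0$, and add $\pm1$ to one wire in the middle of the first stem, according to the sign of $\partial T_*$. This defines a $1$-cycle $B_\lambda$. By Lemma \ref{l4} and the choice of $N_0$, it bounds a chain $M_\lambda[0]$ on $M_\lambda$ such that, for all $a\in H_2(K)$,
\begin{equation}\label{5a4}
\text{the multiplicities of $M_\lambda[a]:=M_\lambda[0]+a$ on $M'_\lambda$ are nonzero modulo $P$.}
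\end{equation}
We also join the wires by arcs, using the third coordinate of $y$ in \eqref{5a2}. We get a connected graph $A_\lambda\subset U(C_\kappa\e)$, at distance at least $\mu\e/C_\kappa$ from $M'_\lambda$. There is a Lipschitz loop $u_\lambda:S^1\to A_\lambda$, continuous in $\lambda$, whose image as a current is $B_\lambda$.

\begin{lem}\label{l5b}
Let $R$ be an integral $2$-current with $\partial R=B_\lambda$ in $U(1/C_\kappa)$. If $B_r$ is centered on $K_\lambda$, $q\ge1$ and $q\e\le r\le1/C_\kappa$, then
\[
\Sz\big(R\res(B_r\cap U(C_\kappa q\e))\big)\ge\cH^2(K_\lambda\cap B_r)-C_\kappa(r^2/q+r^3+q\e r).
\]
\end{lem}

\begin{proof}
Work in a chart, divide lengths by $\e$, and slice by the coordinate along the wires. Choose the tip $p$ in each kink that lies at distance at least $2q$ from the junction and from the boundary of the ball. The tips of a leg have the same sign, so the decomposition of the slice into arcs gives, for each chosen tip, an arc that starts there and reaches distance $q$. Stop it at that moment. A component of the union of these arcs that contains $l$ chosen tips has length at least $\max(q,l-1)\ge lq/(q+1)$. We sum and use the coarea formula.
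\end{proof}

If we cover most of $K_\lambda$ by small disjoint balls, we get that for $\e$ small,
\begin{equation}\label{5a5}
\Sz(R\res U(\alpha/2))\ge\cH^2(K_\lambda)-\mu .
\end{equation}

\section{Films near the complex}\label{S6}

Let $D_r$ be the disk of radius $r$ in $\R^2$, and set $\mathcal O=D_3\times B(0,100)\subset\R^2\times\R^{23}$.

\begin{defi}
An \underline{$\eta$-film} of shape $\lambda$ is an integral $4$-current $S$ in $\mathcal O$ such that:
\begin{enumerate}
\item $\partial S=D_3\times B_\lambda$ in $\mathcal O$;
\item $\Sz(S\res A)\le(1+\eta)\Sz(R)+\eta$ whenever $A$ is a Borel set and $R-S\res A$ is an integral cycle with compact support in $\mathcal O$;
\item outside the $\eta$-neighborhood of $D_3\times A_\lambda$, the mean curvature of $S$ is at most $\eta$, and the part of $\spt S$ inside it has measure at most $\eta$.
\end{enumerate}
\end{defi}

We assume that $\eta\le\e^5$. By Lemma \ref{l2a}, the size of $S$ in a small ball of radius $r\ge\e$ is at most $C_\kappa r^4$, and
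\begin{equation}\label{6a1}
\Sz\big(S\res(D_2\times B(0,20))\big)\le C,\quad\text{with $C$ independent of $\kappa$.}
\end{equation}

\begin{pro}\label{p6}
We can choose $\alpha\le\kappa/10$, $H$, and then $\mu,\e,\eta$ as small as we want in the order \eqref{2a1}, so that the following holds. Let $S$ be an $\eta$-film whose support in $D_2\times B(0,20)$ lies in $D_2\times U(\alpha)$. Then over $D_1$ this part of the support lies in $D_1\times U(H\e)$, and near $D_1\times M'_\lambda$ it is a small $C^1$ perturbation of $D_1\times M_\lambda$.
\end{pro}

Here is how this will be used. For $b\in H_2(K)$, give each perturbed face of $D_1\times M'_\lambda$ the multiplicity of $b$. We get a cycle $Z[b]$ over $D_1$ which is carried by $\set(S)$. So adding $Z[b]$ does not increase the size at all. No error, however small, would be acceptable here, because we will do this over very large regions.

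\begin{proof}
{\bf Step 1: confinement.} Suppose that the support lies in $U(b)$ over $D_\tau$, with $H\e\le b\le\alpha$. We claim that it lies in $U(b/2)$ over $D_{\tau-C_\kappa b}$. Fix large constants $N$ and $q$, and a point of $D_{\tau-2Nb}\times K_\lambda$. Let $m(r)$ be the size of $S$ in the ball $B_r$ around this point, outside of $D_2\times U(C_\kappa q\e)$.

In a chart, let $\varrho$ be the Lipschitz retraction onto the model. Compare $S\res B_r$ with its image by $\varrho$, joined to the slice on $\partial B_r$ by the linear homotopy. The image lies in $(D_2\times M_\lambda)\cap B_{r+C_\kappa q\e}$, except for a part of size at most $C_\kappa(m(r)-m(r-C_\kappa b))$. The homotopy costs at most $C_\kappa b\,m'(r)$, plus $C_\kappa q\e$ times the size of the slice. We use \eqref{5a3}, subtract the lower bound of Lemma \ref{l5b} integrated in $s$, and average over the radii in $[r,r+b]$. For $C_\kappa b\le r\le Nb$ this gives
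\[
m(r-C_\kappa b)\le C_\kappa\big(m(r+b)-m(r-C_\kappa b)\big)+C_{\kappa,N}\Big(\frac1q+\mu+b+\frac{q\e}b\Big)b^4 .
\]
We iterate, starting from $m(Nb+b)\le C_\kappa N^4b^4$, and get
\[
b^{-4}m(2b)\le C_\kappa N^4e^{-N/C_\kappa}+C_{\kappa,N}(1/q+\mu+\alpha+q/H).
\]
Choose $N$, then $q$ and $\alpha$, then $H$, and take $\mu$ small. The right-hand side is then so small that a point of $\spt S\cap B_b$ outside $U(b/2)$ would contradict the lower density bound. The claim follows. By induction, the support lies in $U(H\e)$ over $D_{3/2}$.

The retraction on $K_\lambda$ now shows that this part of $S$ is homologous to some $D_{3/2}\times M_\lambda[a]$ within $U(C_\kappa\e)$. Choose $H'$ large, depending on $\kappa$ and $H$. By \eqref{5a4}, the flux of $S$ through each wall of a block is nonzero modulo $P$.

\ms\noindent{\bf Step 2: blow-up.} Fix $\mu$. If the proposition fails, we get counterexamples with $\e\to0$ and $\eta\le\e^5$. Blow them up by $1/\e$, in charts centered at points of $D_1\times M'_\lambda$ where the conclusion fails. A sliding deformation along the wires does not change $\partial S$, so the theorem on limits applies. We get a sliding minimal set $E$, with bounded measure in unit balls. The currents converge modulo $P'$ to a chain supported in $E$, so almost every slice of $E$ is admissible. It is enough to prove that $E=M:=\R^3\times\cN$, because the regularity theorem then gives a contradiction.

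Call cell the product of a half-open unit cube of $\R^3$ with a half-open block. For a cell $q$, set $e(q)=\cH^4(E\cap q)-\cH^4(M\cap q)$. By Lemma \ref{l5a}, $e(q)\ge0$, and $E=M$ if all the $e(q)$ vanish. Let $e^*(q)$ be the sum of $e$ over the cells within distance $C_1$ of $q$, and say that $q$ is regular if $e^*(q)\le\tau$. By compactness of the translates of $E$, if $C_1$ is large and $\tau$ is small, $E$ is close to $M$ near each regular cell. By the regularity theorem it is a $C^1$ perturbation of $M$ there, up to the wires. By \eqref{5a1} and the remark after it, $\int\dist(\cdot,M)^2\le Ce^*(q)$ near $q$. So the $C^1$ norm of the perturbation is at most $Ce^*(q)^{1/2}$.

Near the regular cells, define $\Theta:E\to M$ slice by slice. On each edge, $\Theta$ is the orthogonal projection on the direction of the model edge, followed by the affine map that matches the endpoints. Then $|\Theta-I|+|D(\Theta-I)|\le Ce^*(q)^{1/2}$. Extend $\Theta$ to a Lipschitz map of the whole space, with bounded displacement, that fixes the wires. Let $\varrho$ be the retraction on $M$, and set $\Psi=I+\chi\,(\varrho\circ\Theta-I)$, where $\chi$ is a cut-off between $B_R$ and $B_{R+1}$.

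We compare $\Psi(E)$ with $E$. In $B_{R-C}$ it is contained in $M$, and outside $B_{R+C}$ it is $E$. Let $q$ be one of the remaining cells. If all the cells near $q$ are regular, $\Psi(E)\cap q$ is a Lipschitz perturbation of $M$ that preserves the slices and the wires. By \eqref{5a1} and the coarea formula, its excess is at most $C$ times the square of the Lipschitz norm, hence at most $C$ times the sum of $e$ over nearby cells. Otherwise, this sum is at least $\tau$, and the same estimate holds because the measure of $\Psi(E)\cap q$ is bounded. So the total excess $\mathcal E(R)$ of the cells that meet $B_R$ satisfies
\[
\mathcal E(R-C)\le C\big(\mathcal E(R+C)-\mathcal E(R-C)\big).
\]
Thus $\mathcal E$ vanishes or grows exponentially. Since $\mathcal E(R)\le CR^4$ for large $R$, it vanishes.
\end{proof}

\section{A stiff sheet with a free boundary}\label{S7}

We return to $X$. For $s\in\T^2\sm\{0\}$, set
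\begin{equation}\label{7a1}
\begin{gathered}
\dd=2-\cos s_1-\cos s_2,\qquad\zeta=(\sin s_1,\sin s_2)/\dd,\\
L=L_0\dd,\qquad\rho=\rho_0(\cosh\zeta_1\cosh\zeta_2)^{-1/(2k+6)},\qquad t_0=k/\delta ,
\end{gathered}
\end{equation}
and $L(0)=\rho(0)=0$. Near $s=0$, $\zeta$ is close to an inversion, and $|D\zeta|\simeq1/\dd$. The complex will have diameter about $\rho(s)$, and we will control it from the much larger distance $L(s)$. We use the normalized coordinates
\begin{equation}\label{7a2}
\hat y=(\hat z,\hat x)=(z/\rho,\ x/\rho-t_0e_1).
\end{equation}
For bounded $\hat y$ and large $k$, the weight $W$ is close to a multiple of $\rho^k\exp(\delta\hat x_1+|\hat z|^2/2\delta^2)$. So it is almost constant on $\{z=0\}$, and very large as soon as we leave this space.

\ms\noindent{\bf The shapes.} Fix a large even integer $j_0$. In the $\zeta$-plane, take the nodes $n_j=(j,(-1)^j)$, $j\ge j_0$. The edge $[n_j,n_{j+1}]$ gets the index $1$ if $j$ is even and $2$ if $j$ is odd. The edge $[n_j,n_{j+2}]$ gets the index $3$ if $j$ is even and $4$ if $j$ is odd. The strip of an edge is its $\frac1{100}$-neighborhood. We choose smooth functions $\lambda_i(\zeta)\in[0,1]$ with bounded derivatives, equal to $1$ on the strips of index $i$ and to $0$ at distance $\ge\kappa$ from them. This defines the shape $\lambda(s)$.

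We need a small piece of boundary to start the growth of the labels. Let $\gamma$ be the segment where the axis $\{\zeta_2=0\}$ meets the strip of $[n_{j_0},n_{j_0+1}]$, extended by $\kappa$ at both ends. Let $\Gamma_1$ be the smooth $3$-sphere whose slice over $s\in\gamma$ is a sphere centered at $0$ in the space of $\hat x^{(1)}$, with radius $1$ in the strip and decreasing to $0$ at the ends of $\gamma$. It will be oriented in Section \ref{S10}. Our boundary is
\[
\Gamma'=\Gamma_0\cup\Gamma_1,\qquad\Gamma_0=\partial\{x=0,\ r\le1\}.
\]

\ms\noindent{\bf An approximate sheet.} Write $z=re^{i\theta}$. We convolve the loop $u_{\lambda(\zeta)}(\theta)$ with a Gaussian in $\zeta$ and a Fej\'er kernel in $\theta$. This approximates it within $\eta_1/2$ by a finite sum $\sum_lc_l(\zeta)e^{il\theta}$, where the $c_l$ are entire and bounded for $|\mathrm{Im}\,\zeta|\le1$. Define nonnegative exponents by $\gamma_l(\gamma_l+k)=l^2$ and $\gamma_*(\gamma_*+k)=k/a$. They tend to $0$ as $k\to\infty$, and $t_0\gamma_*\le\delta^3$. Set
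\[
u_0(s,z)=t_0r^{\gamma_*}V_*(s,r)\,e_1+\sum_lr^{\gamma_l}V_l(s,r)\,e^{il\theta}.
\]
Each $V$, with its exponent $\gamma$, is the series $\sum_jr^{2j}V^j(s)$ defined by
\[
V^{j+1}=\frac{-\Delta V^j}{(2j+2)(2j+2+k+2\gamma)},\qquad V_*^0=\rho^{1-\gamma_*},\qquad V_l^0=\rho^{1-\gamma_l}c_l(\zeta).
\]
The functions $V^0$ extend holomorphically to the complex ball $B(s,\dd/C)$, where they are at most $C\rho(s)^{1-\gamma}$. By Cauchy's estimates the series converge for $r\le4L$, and there
\begin{equation}\label{7a3}
\Delta u_0+\frac kr\,\partial_ru_0=\frac k{ar^2}\langle u_0,e_1\rangle e_1 ,
\end{equation}
with the Laplacian in $(s,z)$. If $L_0\le1/t_0$, we also get, with $r_+=\max(1,r/\rho)$,
\begin{equation}\label{7a4}
|u_0|\le Ct_0\rho\,r_+^{1/4},\qquad r|Du_0|+r^2|D^2u_0|\le C\rho\,r_+^{1/4},
\end{equation}
where $C$ does not depend on $\delta$ or the later constants. Finally,
\begin{equation}\label{7a5}
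|u_0/\rho-t_0e_1-u_{\lambda(s)}(\theta)|\le3\eta_1/4\quad\text{for }\eta_1\rho\le r\le\rho .
\end{equation}
We cut $u_0$ off between $r=3L$ and $r=4L$, and set $w=x-u_0(s,z)$.

Call a function \underline{negligible} if for all $j$ and $N$, its derivatives of order $j$ are at most $C_{j,N}\,\rho_0^{1/10}L^N$ in $\{r\ge L/4\}$, with $C_{j,N}$ independent of $\rho_0$. Since $\rho/\rho_0$ vanishes to infinite order at $s=0$, $u_0$ is negligible.

\ms\noindent{\bf The free boundary problem.} Set
\begin{equation}\label{7a6}
\psi=r^2-L^2+\langle v,w\rangle-4|w|^2,\qquad\Omega=\{\psi<0\}\cap X^*,
\end{equation}
where $v=(I+Du_0Du_0^T)^{-1}Du_0\nabla(r^2-L^2)$, cut off between $r=3L/4$ and $r=L/2$. This negligible term makes the graph of $u_0$ orthogonal to the free boundary $\{\psi=0\}$. Indeed, a direct computation gives, on the free boundary,
\begin{equation}\label{7a7}
Dw\,\nabla\psi=-8w+o(|w|),\qquad\nabla r\cdot\nabla\psi=2r+o(r),\qquad r^2=L^2+4|x|^2+o(r^2),
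\end{equation}
where the relative errors are small with $L_0$ and $\rho_0$.

Let $\cC_\Omega$ be the class of locally integral $4$-currents in $\Omega$ with bounded support, $\Ma_W<\infty$ and boundary $\Gamma_1$ in $\Omega$, whose projection on the $(s,z)$-space has multiplicity $1$ on $\{0<r<L/2\}$. It contains the restrictions to $\Omega$ of the elements of $\cC(\Gamma')$. The latter class is not empty: add to $\{x=0,\ r\le1\}$ the cone obtained by shrinking $\Gamma_1$ in the variables $(t,z)$.

Set $\phi_0=r^2+2|x|^2-4L^2$. For $\sigma>0$ and $R\ge1$, the functional $\Sz_W+\sigma\Ma_W$ has a minimizer among the elements of $\cC_\Omega$ supported in $\{\phi_0\le R\}$, by compactness.

\begin{lem}\label{l7}
Let $T$ be such a minimizer, or a minimizer of $\Sz_W$ in $\cC_\Omega$. Then on $\spt T$,
\begin{equation}\label{7a8}
r^2+2|x|^2\le4L^2,\qquad\text{and}\qquad|w|\le\eta_1^2\rho^2/r\ \text{ when }r\ge\eta_1\rho .
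\end{equation}
\end{lem}

\begin{proof}
We use the maximum principle for varifolds, as in \cite{Wh2}. For a $4$-plane $\Pi$, identified with its orthogonal projection, set
\[
\cL\phi=\tr_\Pi D^2\phi+\nabla\log W\cdot\nabla\phi=\tr_\Pi D^2\phi+\frac kQ\,\mathcal V\phi,\qquad\mathcal V=r\partial_r+\frac ta\partial_t .
\]
Let $\chi\ge0$ be nondecreasing. If $\nabla\phi\cdot\nabla\psi<0$ at the relevant points of the free boundary, we can flow $T$ by $-\chi(\phi)\nabla\phi$ and restrict it to $\Omega$. So
\begin{equation}\label{7a9}
\int_{\set(T)}\big(\chi'(\phi)|\Pi\nabla\phi|^2+\chi(\phi)\cL\phi\big)(1+\sigma|\theta|)W\le0,
\end{equation}
where $\Pi$ is the tangent plane and $\theta$ the multiplicity.

Take $\phi=\phi_0$, whose flow preserves $X^*$ and the constraint. Any $4$-plane contains two directions with $ds=0$, so $\cL\phi_0\ge4-CL_0^2>0$. On the free boundary, $\nabla\phi_0\cdot\nabla\psi=8L^2-4r^2+o(r^2)$ and $\phi_0=\frac32(r^2-3L^2)+o(r^2)$. So the former is negative where $\phi_0>0$, and \eqref{7a9} gives the first estimate.

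Next let $\beta$ be smooth and concave, with $\beta(\tau)=\tau$ on $[0,1]$ and $\beta=3/2$ on $[2,\infty)$. Set $b=|w|$, $\Phi=r^2\beta(b/r)$ and $\phi=\Phi-\eta_1^2\rho^2$. We have to show that $\phi\le0$ on $\spt T$. Otherwise $\phi$ has a positive maximum, at points where $r,b,\rho>0$. On the free boundary $\Phi=rb$, and \eqref{7a7} gives $\nabla\phi\cdot\nabla\psi=(-6+o(1))\Phi<0$ at these points. We use \eqref{7a9} with $\chi=(\phi-c)_+^2$, and let $c$ tend to the maximum. We find a maximum point and a plane with $\Pi\nabla\phi=0$ and $\cL\phi\le0$.

Rescale so that $\rho=1$ at this point. The derivatives of $\rho^2$ of order $j\le2$ are at most $C(L_0/L)^j$, and $Q\le4L^2$. Hence
\begin{equation}\label{7a10}
|\Pi\nabla\log\Phi|\le1/r,\qquad\cL\Phi\le\Phi/Q .
\end{equation}
If $b\ge2r$, then $\cL\Phi\ge2k\Phi/Q$, which is impossible. So $b\le2r$. Also $r\ge\eta_1/2$. By \eqref{7a4}, $t^2/a\le C(b^2+k\delta^2r_+^{1/2})$, so that $kr^2/Q\ge\eta_1^2/(C\delta^2)$ is as large as we want. By \eqref{7a3},
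\begin{equation}\label{7a11}
\mathcal Vw=\frac{w_1}ae_1+\frac{r^2}k\Delta u_0 .
\end{equation}
Fix a large $R_1$, independent of $\delta$. Suppose that $r\le R_1$ or $b\ge r$. Then $b\ge r/C$ and $|D^2\Phi|\le C\Phi/r^2$. By \eqref{7a11}, $\mathcal V\Phi\ge\Phi/2$. So $\cL\Phi/\Phi\ge k/2Q-C/r^2\ge k/4Q$, which contradicts \eqref{7a10}.

We are left with $r\ge R_1$ and $\eta_1^2/r\le b\le r$, where $\Phi=rb$. We have $\cL\log r\ge k/Q-1/r^2$, and
\[
\cL\log b=b^{-2}\big(|Dw\,\Pi|^2-2|\Pi\nabla b|^2+\langle w,\cL w\rangle\big),
\]
where $|\Pi\nabla b|\le2b/r$ by \eqref{7a10}. By \eqref{7a11},
\[
\cL w=\frac{kw_1}{aQ}e_1-\frac{t^2}{aQ}\Delta u_0+(\Delta u_0-\tr_\Pi D^2u_0).
\]
The first term has the good sign. The last one is at most $C|D^2u_0|\,|Dx\,\Pi|^2$. So by \eqref{7a4},
\[
-\frac{\langle w,\cL w\rangle}{b^2}\le\frac{Cr^{-7/4}}b\Big(\frac{b^2+k\delta^2r^{1/2}}Q+|Dw\,\Pi|^2+r^{-3/2}\Big)\le\frac k{2Q}+\frac{|Dw\,\Pi|^2}{b^2}+\frac1{r^2}
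\]
if $R_1$ is large. Thus $\cL\Phi/\Phi\ge\cL\log\Phi\ge k/2Q-10/r^2\ge k/4Q$, which is again impossible.
\end{proof}

In particular the minimum does not depend on $R$. So the minimizers $T_\sigma$ satisfy
\begin{equation}\label{7a12}
\lim_{\sigma\to0}\Sz_W(T_\sigma)=m_\Omega:=\inf\{\Sz_W(T)\,;\,T\in\cC_\Omega\}.
\end{equation}

\section{We replace the free boundary with a smooth weight}\label{S8}

\begin{pro}\label{p8}
There is a weight $f'$, with $f'-1$ negligible and supported in $\{L/2\le r\le3L,\ |x|\le r\}$, such that if $\Sz_{f'W}$ has a minimizer in $\cC(\Gamma')$, then $\Sz_W$ has a minimizer in $\cC_\Omega$.
\end{pro}

\begin{proof}
We first describe $T_\sigma$ in $\{r\ge L/4\}$, for $\sigma$ small. By \eqref{7a8}, $|x|\le C\rho^{1/2}$ there. Use the coordinates $(s,\theta,\psi,x)$, and let $m(\tau)$ be the value of $\Sz_W+\sigma\Ma_W$ in the cylinder over a ball of radius $\tau\le cL$ of the space $\{x=0\}$. Moving $x$ to $0$ in these coordinates preserves $\Omega$, and the image of $T_\sigma$ has multiplicity $1$. So
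\[
m(\tau)\le(1+\sigma)m_0(\tau)+C\rho^{1/2}m'(\tau),
\]
where $m_0(\tau)$ is the weighted area of the part of the ball in $\Omega$. Since $m$ is bounded, we get $m(\tau)\le(1+\sigma)m_0(\tau+\rho^{1/4})+C\exp(-\rho^{-1/4}/C)$. For $c$ small, depending on $k$, the hypotheses of Allard's theorem and of \cite{GJ} follow. So $T_\sigma$ is the graph of a function $u_\sigma(s,z)$ with small gradient, and it meets the free boundary orthogonally. In our coordinates, $u_\sigma$ solves a uniformly elliptic system with a natural boundary condition. Schauder estimates give $|D^ju_\sigma|\le C_jL^{1-j}$, and by interpolation $u_\sigma$ is negligible, uniformly in $\sigma$.

Extend $u_\sigma$ across the free boundary with a smooth extension operator in the variable $r$. Cut it off so that it vanishes for $r\ge2L$, and also for $r\le L/2$, without changing it on the inner side for $r\ge3L/4$. A subsequence converges smoothly to a negligible function $u$. Write $q=(s,z)$ and $\psi_0(q)=\psi(q,u(q))$. Let $G$ be the graph of $u$ over $\{\psi_0>0\}$, and set $G_1=G\cap\{r<1\}$. We will take $f'=1$ on $\Omega\cup G$. If we complete $T_\sigma$ with the exterior part of the graph of $u_\sigma$, \eqref{7a12} then gives
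\begin{equation}\label{8a1}
\inf_{\cC(\Gamma')}\Sz_{f'W}\le m_\Omega+\Sz_W(G_1).
\end{equation}

For the lower bound we build a retraction onto $G$, whose domain avoids $\Omega$. On $\{5|x|\le r\}$, set
\[
\Xi(q,x)=(q-Du(q)^Tx,\ u(q)+x),\qquad\mathcal R_0(s,z,x)=(s,(1-25|x|^2/r^2)z,0).
\]
The map $\Xi-I$ is negligible, and $\Xi$ sends the $x$-directions to the normal spaces of the graph. Set $\mathcal R=\Xi\circ\mathcal R_0\circ\Xi^{-1}$ and $\mathcal U=\mathcal R^{-1}(G)$.

By the orthogonality at the free boundary, the derivative of $\psi\circ\Xi$ in $x$ at $x=0$ vanishes where $\psi_0=0$. It is also negligible. Hence
\begin{equation}\label{8a2}
\psi\circ\Xi(q,x)\ge\psi_0(q)/2-5|x|^2\quad\text{when }\psi_0(q)\ge0 .
\end{equation}
Since $\partial_r\psi_0\ge r$ for $r\ge L/2$, a point $\Xi(q,x)$ of $\mathcal U$ satisfies $\psi_0(q)>12|x|^2$. So $\mathcal U\cap\Omega=\emptyset$.

Let $J=\|\wedge^4D\mathcal R\|\,(W\circ\mathcal R)/W$. The analogous quantity for $\mathcal R_0$ is at most $(1-25|x|^2/r^2)^k(1+C|x|^2/r^2)\le1-2|x|^2/r^2$. The two differ by a negligible perturbation, and $J=1$ on the graph, where $D\mathcal R$ is an orthogonal projection. So
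\[
J\circ\Xi(q,x)\le1+\langle\mathfrak h(q),x\rangle-|x|^2/r^2,
\]
where $\mathfrak h$ is the derivative of $J\circ\Xi$ in $x$ at $x=0$. It is negligible, and it represents the weighted mean curvature of the graph. So it vanishes for $r\ge2L$, and on $\{r\ge3L/4,\ \psi_0\le0\}$. In particular it vanishes to infinite order on $\{\psi_0=0\}$. For $\psi_0(q)>0$, set
\[
f'\circ\Xi(q,x)=1+\langle\mathfrak h(q),x\rangle\,\chi\big(L|x|/\psi_0(q)\big),
\]
where $\chi=1$ on $[0,\frac1{200}]$ and $\chi=0$ on $[\frac1{100},\infty)$. Set $f'=1$ elsewhere. Then $f'-1$ is smooth and negligible, and it vanishes on $G$ and, by \eqref{8a2}, on $\Omega$. Where $\chi<1$ we have $|x|\ge\psi_0/200L$, hence $|\mathfrak h||x|\le|x|^2/r^2$. So $f'\ge J$ on $\mathcal U$.

Let $T\in\cC(\Gamma')$. The map $\mathcal R:\mathcal U\to G$ is proper on bounded sets. The image of $T\res\mathcal U$ has bounded support and boundary $\Gamma_0$ in $G$, so it is $G_1$ by the constancy theorem. Therefore
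\[
\Sz_{f'W}(T)\ge\Sz_W(T\res\Omega)+\Sz_W(G_1).
\]
If $T$ is a minimizer, this and \eqref{8a1} show that $\Sz_W(T\res\Omega)=m_\Omega$.
\end{proof}

Note that $f'\to1$ in $C^\infty$ when $\rho_0\to0$. By Propositions \ref{p3} and \ref{p8}, Theorem \ref{t2} will follow if we prove that $\Sz_W$ has no minimizer in $\cC_\Omega$. From now on we assume that $T$ is such a minimizer.

\section{The sheet acts as a frame}\label{S9}

Fix $s_0\ne0$. We rescale $X$ by $1/\rho(s_0)$ around the point over $s_0$ where $\hat y=0$, and divide $W$ by its value at this point. We call this the local picture at $s_0$. Over a bounded disk, the shape and the coordinates \eqref{7a2} are then constant, up to errors that tend to $0$ with $\rho_0$, uniformly in $s_0$.

By \eqref{7a5} and \eqref{7a8}, the points of $\spt T$ with $\eta_1\le|\hat z|\le1$ have $\hat x$ within $2\eta_1$ of $u_\lambda(\theta)\in A_\lambda$. We claim that on $\spt T\cap\{|\hat z|\le1,\ |\hat x|\le200\}$,
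\begin{equation}\label{9a1}
|\hat z|\le\delta^3\quad\text{when }\dist(\hat x,A_\lambda)\ge3\eta_1 .
\end{equation}
Indeed, take a cube of half side $c\eta_1$ in the variables $(s,x)$, with centered coordinates $y_i$, around such a point. Over this cube we know that $r\le\eta_1$. Set $g=\sum_i\cosh(y_i/2\delta)$. In this region $k/Q$ is close to $\delta^{-2}$, and $kt/aQ$ is close to $\delta$. So $\cL(r^2)\ge r^2/\delta^2$ and $\cL g\le g/2\delta^2$. By \eqref{7a9}, the function $r^2-\eta_1^2g/\cosh(c\eta_1/2\delta)$ has no positive maximum over the cube, and \eqref{9a1} follows.

On $\{|\hat z|\le\delta^3,\ |\hat x|\le200\}$ we have $|\nabla\log W|\le C\delta$. Any competitor can be projected into $\{|\hat z|\le\delta^3\}$ without increasing its Euclidean size. So Lemma \ref{l2a} applies to $T$ in the balls of radius $\eta_1/10$ centered near $A_\lambda$, at distance at least $4\eta_1$ from it.

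Let $\pi$ be a Lipschitz map that preserves $s$, is the identity where $\dist(\hat x,A_{\lambda(s)})\ge5\eta_1$, and retracts $\{\dist(\hat x,A_{\lambda(s)})\le4\eta_1\}$ onto $\{0\}\times A_{\lambda(s)}$. We obtain it by interpolating with a Lipschitz retraction on the graph, so that on $\{|\hat z|\le\delta^3\}$ its Lipschitz constant does not depend on $\eta_1$. For a generic $c\in(1/2,1)$, set
\[
S=\pi_\#\big(T\res\{r<c\rho\}\big).
\]
The slice of $T$ at $r=c\rho$ has degree $1$ over the variables $(s,\theta)$, and it is close to the loop. So its image by $\pi$ is the family of cycles $B_{\lambda(s)}$. Thus $\partial S$ consists of this family and of $\Gamma_1$.

Let $\mathsf N=\{\dist(\hat x,A_{\lambda(s)})<C\eta_1\}$, with $C$ so large that $S=T$ on $\{r<c\rho\}\sm\mathsf N$. If we cover $\mathsf N$ by balls as above, we see that in each local picture, $\cH^4(\spt S\cap\mathsf N)\le C\eta_1\le\eta/10$.

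Let $A$ be a Borel set. Suppose that $R+Z-S\res A$ is a cycle in $X^*\cap\{r\le\rho\}$, with bounded support and finite weighted mass, and that $Z$ is carried by $\set(S)\sm(A\cup\mathsf N)$. If we add this cycle to $T$, we stay in $\cC_\Omega$. We remove $\set(S)\cap A\sm\mathsf N$, and we add at most $\set(R)$ and $\set(S)\cap A\cap\mathsf N$. Hence
\begin{equation}\label{9a2}
\Sz_W(S\res A)\le\Sz_W(R)+2\,\Sz_W(S\res(A\cap\mathsf N)).
\end{equation}
In the local picture at $s_0$ we can do the same construction with the fixed graph $A_{\lambda(s_0)}$, and this only changes $S$ in $\mathsf N$. By \eqref{9a1} and \eqref{9a2}, we obtain an $\eta$-film, provided that $\dist(s_0,\gamma)\ge5\rho(s_0)$.

\section{The multiplicities blow up}\label{S10}

In this section, constants $C$ without an index do not depend on $\kappa$ or on the later parameters. We multiply $W$ by a constant so that $W=\rho^k$ at $\hat y=0$. Let $\nu$ be the measure on $\T^2$ that gives the weighted size of the part of $S$ where $\hat y\notin U(\alpha/2)$. It is finite. Let $\omega_j$ be the value of $\rho^{k+3}\dd$ at $\zeta=(j,0)$, and set
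\[
e_j=\omega_j^{-1}\,\nu(\{j\le\zeta_1<j+1\}).
\]
Thus $\omega_j$ is the order of the cost of a jump of the label along a unit segment of the $\zeta$-plane. By \eqref{7a1}, $\omega_{j+1}/\omega_j$ is close to $e^{-1/2}$ for $j\ge j_0-1$.

We say that $s$ is good if $\dist(s,\gamma)\ge5\rho(s)$ and the film of the local picture at $s$ satisfies the assumption of Proposition \ref{p6}. Otherwise $s$ is bad. If $s$ is bad and not close to $\gamma$, the lower density bound gives
\begin{equation}\label{10a1}
\nu(B(s,3\rho))\ge\rho^{k+4}/C_\kappa .
\end{equation}
Near a good point, call $S^n$ the part of $S$ where $|\hat y|<20$. The retraction on $K_\lambda$ sends the slices of $S^n$, minus $M_{\lambda(s)}[0]$, to a cycle $a(s)\in H_2(K)$. This is the \underline{label}. It is locally constant, by the constancy theorem.

\begin{lem}\label{l10a}
There is $\tau_0>0$, independent of $\kappa$, with the following property. Let $j\ge j_0+2$, and suppose that $e_i\le\tau_0$ for $j_0-1\le i\le j$. Then for $j_0\le i\le j$, the label takes a constant value $a_i$ on most of the disk $B(n_i,\frac1{100})$. For each edge $[n_i,n_{i'}]$ of index $l$, with $i<i'\le j$,
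\begin{equation}\label{10a2}
\xi_l(a_{i'}-a_i)=0,\quad\text{except that}\quad\xi_1(a_{j_0+1}-a_{j_0})=1 .
\end{equation}
For at least half of the values $\tau\in[\frac14,\frac13]$, the following also holds. At every good point where the line $\{\zeta_1=j+\tau\}$ meets the strip of an edge $[n_i,n_{i'}]$ of index $l$, with $i\le j<i'$, we have $\xi_l(a(s))=\xi_l(a_i)$.
\end{lem}

\begin{proof}
Consider the part in $\{\zeta_1<j+\frac12\}$ of a strip of index $l$. Let $g:\R^{23}\to\R^3$ be Lipschitz, equal to $\hat x^{(l)}$ for $|\hat y|\le5$ and to a fixed unit vector for $|\hat y|\ge10$. In the strip, $g$ sends $U(\alpha)$ and $\Gamma_1$ outside of $B(0,\frac12)$. At a good point $s$, the image by $g$ of the slice of $S$, minus $M_{\lambda(s)}[0]$, winds $\xi_l(a(s))$ times around $B(0,\frac12)$.

Join two good points by a segment of the $\zeta$-plane that does not cross $\gamma$. If their winding numbers differ, the image by $g$ of the slice of $S$ over the segment covers $B(0,\frac12)$. So the part of this slice outside $U(\alpha/2)$ has weighted size at least $\rho^{k+3}/C$. If the segment crosses $\gamma$, the same holds unless the winding numbers differ by the degree of the slice of $\Gamma_1$. We orient $\Gamma_1$ so that this free jump is $+1$ when we go from $n_{j_0}$ to $n_{j_0+1}$, and in this strip we subtract it from $\xi_1(a(s))$.

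By the coarea formula, $\xi_l(a(s))$ is then constant on the good points of all the vertical lines, and of all the lines parallel to the edge, except for a proportion $C\tau_0$ of them. By \eqref{10a1}, the proportion of bad points in the strip is at most $C_\kappa\rho/\dd$, which is small with $\rho_0$. By Fubini's theorem, $\xi_l(a(s))$ takes a single value outside a proportion $C\tau_0$ of the strip. Each disk $B(n_i,\frac1{100})$ lies in the strips of all the edges at $n_i$, and two of these have independent forms $\xi_l$. The lemma follows.
\end{proof}

The relations \eqref{10a2} determine the whole sequence from its first two terms. Indeed, by \eqref{4a2}, for $i>j_0$ the difference $a_{i+1}-a_i$ is $(m_i,0)$ if $i$ is even and $(0,m_i)$ if $i$ is odd. If $a_{j_0+1}-a_{j_0}=(m,1)$, the remaining relations say that
\begin{equation}\label{10a3}
m_{j_0+1}=2m-1\ne0,\qquad m_{i+1}=2m_i .
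\end{equation}
Conversely, any initial part of such a sequence extends to an infinite solution in integers.

\begin{lem}\label{l10b}
We have $\nu(\T^2)\le C\kappa\,\omega_{j_0}$. Under the assumption of Lemma \ref{l10a}, we also have
\[
\nu(\{\zeta_1\ge j+1\})\le\tfrac1{100}\,\nu(\{\zeta_1\ge j\})+C\kappa\,\omega_j .
\]
\end{lem}

\begin{proof}
We start with the second estimate. Let $(a_i^*)$ be the infinite solution of \eqref{10a2} that extends $(a_i)_{i\le j}$. Define $a^*(s)=a_i^*$ on the brick
\[
\{i-1<\zeta_1<i+1,\ (-1)^i\zeta_2>0\}.
\]
Take $D=\{\zeta_1>j+\tau,\ |\zeta|<J+\tau\}$, where $\tau$ is as in Lemma \ref{l10a}. We write $o(1)$ for terms that tend to $0$ when $J\to\infty$. Let $\mathsf W$ be the union of $\partial D$ and of the sides of the bricks in $D$. Each point of $\mathsf W$ outside the outer circle is close to at most one strip. Since $\rho^{k+3}$ decays exponentially in both $\zeta_1$ and $\zeta_2$,
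\begin{equation}\label{10a4}
\int_{\mathsf W}\rho^{k+3}\,d\cH^1\le C\omega_j+o(1).
\end{equation}
Let $\mathsf B$ be the set of points of $D$ within distance $\tau'\rho$ of $\mathsf W$ or of a bad point, where $\tau'\in[1,2]$. Set $\mathsf G=D\sm\mathsf B$, and let $\mathsf B^+$ be the $10\rho$-neighborhood of $\mathsf B$. By \eqref{10a1}, \eqref{10a4} and a covering argument,
\begin{equation}\label{10a5}
\mathcal I:=\int_{\mathsf B^+}\rho^{k+2}\,ds\le C_\kappa\,\nu(\{\zeta_1\ge j\})+C\omega_j+o(1).
\end{equation}

Let $\mathcal M$ be the current over $D$ whose slices, in the coordinates $\hat y$, are the chains $M_{\lambda(s)}[a^*(s)]$. We will replace $S$ with $\mathcal M$ over $\mathsf B$. Over $\mathsf G$ we keep only $S^n$, and change its label to $a^*$ by adding the cycle $Z=Z[a^*-a]$ of Proposition \ref{p6}. So we choose $A$ such that $S\res A=S\res D-S^n\res\mathsf G$. Then
\[
\partial(\mathcal M\res\mathsf B+Z-S\res A)=R_0+R_1,
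\]
where $R_0=\partial(\mathcal M-S\res D)$ lies over $\mathsf W$, and $R_1=\partial((S^n+Z-\mathcal M)\res\mathsf G)$ lies over $\partial\mathsf G$. If $R_i=\partial F_i$, we can apply \eqref{9a2} with $R=\mathcal M\res\mathsf B-F_0-F_1$. Over $\mathsf B$ we compare $\mathcal M$ with the part of $S$ in $U(\alpha/2)$, by \eqref{5a3} and \eqref{5a5}. This gives
\begin{equation}\label{10a6}
\nu(D)\le C_\kappa\mu\,\mathcal I+\Sz_W(F_0)+\Sz_W(F_1).
\end{equation}

The cycle $R_1$ lies in $U(2H\e)$, and its retraction on the complex vanishes, because the labels agree. We fill it by the linear homotopy. By \eqref{6a1}, a good choice of $\tau'$ gives $\Sz_W(F_1)\le C_\kappa\e\,\mathcal I$.

To fill $R_0$ we squeeze the complex onto the spheres. Choose smooth functions $\chi_l(s)\in[0,1]$ that vanish outside the strips of index $l$, and are equal to $1$ in them, except within $\kappa$ of their boundary. Let $\Psi$ be a $C$-Lipschitz map that preserves $s$, is the identity for $|\hat y|\ge15$, and for $|\hat y|\le10$ replaces
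\[
\hat x^{(l)}\quad\text{with}\quad\chi_l(s)\,\hat x^{(l)}/\max(|\hat x^{(l)}|,\tfrac12),\qquad1\le l\le4,
\]
and all the other components of $\hat y$ with $0$. We take for $F_0$ the linear homotopy from $R_0$ to $\Psi_\#R_0$, completed with the cone obtained by shrinking $\Psi_\#R_0$ to $\{W=0\}$ in the variables $(t,z)$. By \eqref{7a8}, the cone over a current $R'$ has weighted size at most $C\int_{\set(R')}LW$.

Call main part of $R_0$ its part over the sides of the bricks, together with its part in $U(\alpha)$ over the good points of the line $\{\zeta_1=j+\tau\}$. We claim that $\Psi$ sends the main part to $0$. Outside the strips this is clear, because the slices are sent to a point. In a strip of index $l$ they are sent to a sphere, with a degree equal to $\xi_l$ of the jump of the label. This vanishes, by \eqref{10a2} on the sides of the bricks and by the choice of $\tau$ on the line. On the main part, $|\Psi-I|\le C\kappa\rho$, except within $\kappa$ of the boundaries of the strips, where $|\Psi-I|\le C\rho$. By \eqref{10a4} and \eqref{6a1}, its contribution to $\Sz_W(F_0)$ is at most $C\kappa\omega_j$, on average over $\tau$.

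The rest of $R_0$ lies over $\partial D$, and contributes at most $C\int LW$. On the line, it consists of the part outside $U(\alpha)$ and the part over the bad points. We average over $\tau$, and use \eqref{10a1}, \eqref{6a1} and $L|D\zeta|\le CL_0$. This bounds the contribution by $C_\kappa L_0\,\nu(\{\zeta_1\ge j\})$. The outer circle contributes $o(1)$ on average, because $\Sz_W(S)<\infty$. So for some $\tau$,
\[
\Sz_W(F_0)\le C\kappa\omega_j+C_\kappa L_0\,\nu(\{\zeta_1\ge j\})+o(1).
\]
All our currents have finite weighted mass, because $D$ stays away from $s=0$. We insert these bounds and \eqref{10a5} in \eqref{10a6}, and let $J\to\infty$. The second estimate follows, because $\mu$, $\e$ and $L_0$ are chosen after $\kappa$.

For the first estimate, take any infinite solution $(a_i^*)$ of \eqref{10a2}. Define $a^*$ as above on the bricks with $i>j_0$, and set $a^*=a^*_{j_0}$ on the rest of $\T^2$. Take $D=\{|\zeta|<J+\tau\}$. There is no vertical line any more, but $R_0$ now contains $-\Gamma_1$, which we count in the main part. Its degree is cancelled by the exceptional jump in \eqref{10a2}. The same proof gives $\nu(\T^2)\le\frac1{100}\nu(\T^2)+C\kappa\omega_{j_0}$.
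\end{proof}

We are now ready to conclude. Choose $\kappa$ small compared to $\tau_0$. The first estimate of Lemma \ref{l10b} gives $e_i\le\tau_0$ for $j_0-1\le i\le j_0+2$. If $e_i\le\tau_0$ up to $i=j$, the second one gives $e_{j+1}\le e_j/10+C\kappa\le\tau_0$. So Lemma \ref{l10a} applies for all $j$, and by \eqref{10a3},
\[
|a_{j+1}-a_j|\ge2^{j-j_0-1}\quad\text{for }j>j_0 .
\]
In the coordinates $\hat y$, a slice of $S^n$ with label $a$ has mass at least $c|a|-c^{-1}$, for some $c>0$ independent of $s$. Hence for infinitely many $j$, the weighted mass of $S$ over $B(n_j,\frac1{100})$ is at least
\[
c'\,2^j\rho^{k+2}\dd^2\ge c''\,2^je^{-j/2}j^{-4},
\]
which tends to $+\infty$. But $\Ma_W(S)$ is finite, because $\Ma_W(T)$ is. So $\Sz_W$ has no minimizer in $\cC_\Omega$. This completes the proof of Theorem \ref{t2}, and Theorem \ref{t1} follows as explained at the end of Section \ref{S3}.
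\qed

\end{document}
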